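\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{Threefolds with every Galois representation\\ in their Chow groups modulo $l$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\text{\bf Z}}
\def\Q{\text{\bf Q}}
\def\C{\text{\bf C}}
\def\P{\text{\bf P}}
\def\F{\text{\bf F}}
\def\O{\mathcal{O}}
\def\X{\mathcal{X}}
\def\H{\mathcal{H}}
\def\V{\mathcal{V}}
\def\arrow{\rightarrow}
\def\Gal{\operatorname{Gal}}
\def\Pic{\operatorname{Pic}}
\def\Der{\operatorname{Der}}
\def\spe{\operatorname{sp}}
\def\QQ{\overline{\Q}}
\def\FF{\overline{F}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

The Chow groups of a smooth complex projective variety can be infinite
modulo a prime number $l$. Schoen discovered this for $l\equiv 1\pmod 3$
\cite{Schoen}. Rosenschon and Srinivas proved it for a very general
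principally polarized abelian 3-fold and almost all $l$ \cite{RS},
and Totaro proved it for the same 3-fold and all $l$ \cite{Totaro}.
Scavia gave examples over $\QQ$ for almost all $l$ \cite{Scavia}.
Behind these results lie the theorems of Clemens and Nori on Griffiths
groups of infinite rank \cite{Clemens, Nori}; see also Voisin \cite{Voisin}.
Totaro's cycles are pullbacks of Ceresa cycles by isogenies, and they
are told apart by the signs through which a Galois group acts on them.
That leaves open what else the Chow group contains.

We show that it contains, as subquotients, all the irreducible mod $l$
representations of $G=\Gal(\QQ/\Q)$. Let $X$ be the geometric generic
principally polarized abelian 3-fold, or the geometric generic quintic
3-fold. Then $CH^2(X)/l$ is the mod $l$ Chow group of a very general
complex member of the family \cite{Lecomte}. The group $G$ acts on it
through the coefficients of Puiseux expansions at a rational point of
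the parameter space, which we take to be the cube of an elliptic curve
or the Fermat quintic. The main result (Theorem \ref{main}) is that, for
every prime number $l$, {\it every irreducible representation of $G$
over $\F_l$ occurs infinitely often in $CH^2(X)/l$, and $G$ acts
faithfully on $CH^2(X)/l$.} This is an analog for algebraic cycles
of the faithful action of $G$ on the fundamental group of
$\P^1-\{0,1,\infty\}$, due to Belyi \cite{Belyi}.

The cycles come from a form of Hensel's lemma (Theorem \ref{lift}),
which holds in every characteristic. Call a smooth projective 3-fold $X$
{\it Calabi-Yau }if $K_X$ is trivial and $H^1(X,\O)=H^0(X,TX)=0$.
In a family of Calabi-Yau 3-folds, every 1-cycle on a fiber over
$\QQ$ or $\overline{\F}_p$ extends to the henselization of the base,
up to rational equivalence. If the Kodaira-Spencer map is injective,
its class in $K_0$ can even be prescribed to any finite order.
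There is a similar statement for abelian 3-folds. For example:

\begin{corollary}
\label{witt}
Let $\X$ be a smooth projective scheme over the Witt vectors
$W(\overline{\F}_p)$ whose special fiber is a Calabi-Yau 3-fold.
Then $K_0(\X)\arrow K_0(\X\otimes \Z/p^n)$ is surjective for every $n\geq 1$.
\end{corollary}

Green and Griffiths, and Bloch, Esnault and Kerz, studied the lifting
of cycle classes to the inverse limit of $K_0$ of the infinitesimal
neighborhoods of a fiber \cite{GG, BEKp, BEK0}. The remaining problem is to
algebraize such formal classes, which is not always possible
\cite[Appendix B]{BEK0}. (For zero-cycles, see L\"uders \cite{Luders}.)
Corollary \ref{witt} says that on a Calabi-Yau 3-fold the algebraic
classes are dense among the formal ones.

The main theorem also shows that the Ceresa cycles account for only
a small part of the Chow group.

\begin{corollary}
\label{ceresa}
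Let $X$ be a very general principally polarized complex abelian 3-fold,
and let $l$ be any prime number. The pullbacks of Ceresa cycles by
isogenies generate a subgroup of infinite index in $CH^2(X)/l$.
\end{corollary}

A given curve on a Calabi-Yau 3-fold often does not deform with the 3-fold
\cite{AK, CK}. We remove the obstruction by attaching complete intersection
curves to it. By Serre duality, it is enough to make the resulting
configuration infinitesimally rigid, and we do that by encoding the
coordinates of points in incidences of lines and planes. This encoding is
von Staudt's, as used by Mn\"ev and Vakil \cite{Mnev, Vakil}. The idea of
attaching curves to kill obstructions is familiar from the work of Graber,
Harris and Starr \cite{GHS}, and the idea of killing a tangent space and a dual
obstruction space together is familiar from Ramakrishna's work on Galois
representations \cite{Ramakrishna}. To show that the new cycles survive
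modulo $l$, we follow Bloch-Esnault \cite{BE} and Totaro.

The hypotheses in the lifting theorem are needed. The analogous statement
for sextic 3-folds is false: there are differences of lines on the Fermat
sextic with Abel-Jacobi invariant of infinite order, whereas the Abel-Jacobi
map of a very general sextic has torsion image, by Green and Voisin
\cite{Green}. Nor can $\QQ$ be replaced by $\C$: the lines on the Fermat
quintic have uncountably many Abel-Jacobi invariants, while cycles on the
generic quintic give only countably many normal functions. Finally,
the main theorem concerns generic fibers. We do not know whether $G$ can act
faithfully on $CH^2(X_{\QQ})/l$ for a variety $X$ defined over $\Q$.

\section{Frameworks}
\label{frameworks}

In the first three sections, $k$ is either $\overline{\F}_p$ or an
algebraically closed field of finite transcendence degree over $\Q$,
and $A$ is an Artin local ring with residue field $k$. Let $X_A$ be a smooth
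projective scheme over $A$ whose reduction $X$ over $k$ is a connected
3-fold. Dropping the subscript $A$ always means reduction to $k$.
Only the case $A=k$ is needed for Theorem \ref{main}.

A {\it curve }in $X_A$ means a closed subscheme $C_A$, flat over $A$, such that
$C$ is a reduced local complete intersection of pure dimension 1.
A {\it framework }is a finite list of curves $C_{i,A}$ in $X_A$, with
repetitions allowed, together with a finite set of joints. A {\it joint }is a pair of
$A$-points in the smooth loci of two members $C_{i,A}$ and $C_{j,A}$ of the list,
with the same image $P$ in $X_A(A)$, such that the tangent lines $T_PC_i$ and
$T_PC_j$ are different. We require that no point of the disjoint union
$\coprod C_i$ belongs to two joints. The curves may have other intersections in
$X$, and those are ignored.

Let $N_i$ be the normal bundle of $C_i$ in $X$. A {\it motion }of the framework
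is a collection of sections $s_i\in H^0(C_i,N_i)$ such that, at each joint,
$s_i$ and $s_j$ have the same image in the 1-dimensional space
$T_PX/(T_PC_i+T_PC_j)$. Every vector field on $X$ induces a motion.

Gluing the curves at the joints gives a scheme $D_A$, flat over $A$, with a finite
morphism $f\colon D_A\arrow X_A$. The curve $D$ is a reduced local complete
intersection, possibly disconnected, and $D\arrow X$ is unramified.
So it has a normal bundle $N_f$ of rank 2, with determinant
$\omega_D\otimes f^*K_X^{-1}$.

\begin{lemma}
\label{duality}
Suppose that $K_X$ is trivial, and consider a framework whose space of motions
has dimension $q$. After discarding some of the joints, we have
$h^1(D,N_f)\leq q$.
\end{lemma}

\begin{proof}
Each joint $P$ imposes one linear equation $\rho_P=0$ on
$\bigoplus H^0(C_i,N_i)$. Keep a set of joints whose equations form a basis for
the span of all these equations. The space of motions does not change.
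Since $N_f^*\otimes\omega_D\cong N_f$, Serre duality gives
$h^1(N_f)=h^0(N_f)$. So it suffices to show that every section $s$ of $N_f$
restricts to a motion.

At a joint $P$, choose formal coordinates $x,y,z$ on $X$ such that the two
branches $C_i$ and $C_j$ are the $x$-axis and the $y$-axis. Thus
$\rho_P(t)=t_i(z)(P)-t_j(z)(P)$. The ideal of $D$ is $(xy,z)$. Put $\alpha=s(xy)$
and $\beta=s(z)$, which are functions on $D$. The restrictions of $s$
to the branches are
$$s_i=\frac{\alpha}{x}\,\partial_y+\beta\,\partial_z,\qquad
s_j=\frac{\alpha}{y}\,\partial_x+\beta\,\partial_z.$$
Let $t=(t_i)$ be any element of $\bigoplus H^0(C_i,N_i)$. A nonzero 3-form on $X$,
locally $u\,dx\,dy\,dz$, turns $s_i\wedge t_i$ into a section of $\omega_{C_i}$
with at most simple poles at the joints. The residues at $P$ on the two branches
are the values at $P$ of $u\alpha\, t_i(z)$ and $-u\alpha\, t_j(z)$. By the residue
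theorem on each $C_i$,
$$\sum_P u(P)\alpha(P)\rho_P(t)=0.$$
The $\rho_P$ are linearly independent, and so $\alpha(P)=0$ at every joint.
Therefore the $s_i$ are regular. They form a motion because $\beta$ has the same
value at $P$ on both branches.
\end{proof}

\section{Rigid frameworks}
\label{rigidity}

Consider the following condition on $X_A$.
\begin{equation}
\text{No nonzero derivation $A\arrow k$ extends to a derivation
$\O_{X_A}\arrow \O_X$.}\tag{$*$}
\end{equation}
Derivations here are only required to be $\Z$-linear. The condition is automatic
if $A$ is $\QQ$ or $W_n(\overline{\F}_p)$, since these rings have no nonzero
derivations to $k$. If $A$ is a $\QQ$-algebra with residue field $\QQ$,
it says that the Kodaira-Spencer map is injective. If $A=k$ is an algebraic closure
of $\Q(t)$, it says that $d/dt$ has nonzero Kodaira-Spencer class.

\begin{lemma}
\label{rigid}
Assume $(*)$. Let $L$ be a sufficiently high power of an ample line bundle
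on $X_A$, and let $C_A$ be a curve in $X_A$ which is smooth over $A$.
Then there is a framework, consisting of $C_A$ and $m$ other curves, each the zero
scheme of two sections of $L$, such that every motion is induced by a vector field
on $X$. Such frameworks exist for two consecutive values of $m$.
\end{lemma}

\begin{proof}
We take $L$ so ample that $H^1(X,L^j)=H^2(X,L^j)=0$ for all integers $j\neq 0$,
and that $V=H^0(X,L)$ maps onto the 1-jets of $L$ at any five distinct points.
Every element of $V$ lifts to a section on $X_A$.

The first step is to choose a projection. Four general elements $e_0,\ldots,e_3$
of $V$ define a finite flat morphism $\pi\colon X\arrow \P^3$. Let
$\Delta\subset\P^3$ be the image of the locus where $\pi$ is not etale, and let
$X^0=X-\pi^{-1}\Delta$. Then $\Delta$ contains no line. Indeed, given a line and
five distinct points of $X$, it is $5(2+1)=15$ conditions on $(e_0,\ldots,e_3)$ that
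the five points map into the line and that $\pi$ is ramified at each of them.
For general $\pi$, such lines with five points therefore form a set of dimension
at most $4+15-15=4$. A line in $\Delta$ would give a set of dimension 5.
It follows that there is a number $c$ such that every line meets $\Delta$ in
at most $c$ points.

We can also assume that every component of $C$ meets $X^0$. Namely, for a fixed point
$Q$, a general $\pi$ is etale at $Q$; and for a point $P\neq Q$, which has 3 parameters,
it is $3+1$ conditions that $\pi(P)=\pi(Q)$ and that $\pi$ is ramified at $P$.

Lift $e_0,\ldots,e_3$ to $X_A$, giving a finite flat morphism
$\pi\colon X_A\arrow\P^3_A$. A {\it plane }will mean an $A$-linear combination
$\lambda$ of the $e_i$ with nonzero reduction, or its zero scheme in $\P^3_A$.
A {\it line }$\gamma$ is the intersection of two planes with linearly independent
reductions. Write $S_{\lambda}$ and $C_{\gamma}$ for the inverse images in $X$.
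The scheme $C_\gamma$ is a generically reduced complete intersection, and so
$\pi^{-1}\gamma$ is a curve in $X_A$ in our sense. We use two facts.

\begin{itemize}
\item[(a)] A section of $L$ on $C_{\gamma}$ that vanishes on the fibers of $\pi$ over
two distinct points is zero.
\item[(b)] Let $\gamma$ and $\gamma'$ be lines in a plane $\lambda$ whose reductions
are distinct and meet at $x$. Then sections of $L$ on $C_{\gamma}$ and $C_{\gamma'}$ that
agree on $\pi^{-1}(x)$ come from a unique section of $L$ on $S_{\lambda}$.
\end{itemize}

Fact (a) holds because $H^0(C_{\gamma},L^{-1})=0$. In (b), the two sections glue to a
section on the divisor $C_{\gamma}+C_{\gamma'}$ in $S_\lambda$, which has class $L^2$;
and our vanishing assumption gives $H^0(S_{\lambda},L^{-1})=H^1(S_{\lambda},L^{-1})=0$.

A section $s$ of the normal bundle of $C_{\gamma}$ amounts to sections
$s(\lambda)\in H^0(C_{\gamma},L)$, depending linearly on the planes $\lambda$ that contain
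$\gamma$. In the situation of (b), suppose that $x$ is not in $\Delta$.
To {\it join }a copy of $\pi^{-1}\gamma$ to a copy of $\pi^{-1}\gamma'$ means to put a joint at
each $A$-point over $\gamma\cap\gamma'$. This imposes the condition $s(\lambda)=s'(\lambda)$
on $\pi^{-1}(x)$. We speak of copies of a line, meaning copies of its inverse image.

Let $\V$ be the $k$-vector space of derivations
$v\colon \pi^{-1}\O_{\P^3_A}\arrow \O_X$ that map $A$ into $k$. Each $v$ extends uniquely
to a derivation $\O_{X_A}\arrow\O_X$ over $X^0$. Applying $v$ to the ideal of a curve $C'_A$
gives a section $v_{C'}$ of the normal bundle of $C'$ over $C'\cap X^0$. These sections satisfy
the equation of any joint in $X^0$, since the two branches lie on a smooth surface $z=0$
over $A$, and both sides of the equation are $v(z)(P)$. For a plane $\lambda$, we get a section
$v(\lambda)$ of $L$ on all of $S_{\lambda}$, equal to $e_i\,v(\lambda/e_i)$ where $e_i\neq 0$.

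Every finite subset of $A$ lies in a finitely generated subring $A_1$ such that
$\Der(A,k)=\Der(A_1,k)$. Indeed, $A$ is a finite algebra over $k$ or $W(k)$. So it is obtained by
base change from a finite algebra $A_0$ over $k_0$ or $W(k_0)$ containing the subset, for some
finitely generated field $k_0$ with algebraic closure $k$. Then $A$ is ind-etale over $A_0$, and
$A_0$ is a localization of a finitely generated subring. In particular, $\Der(A,k)$ has finite
dimension. So does $\V$, because its $A$-linear elements form the space $H^0(X,\pi^*T\P^3)$.

The next lemma is a first-order form of von Staudt's construction.

\begin{lemma}
\label{staudt}
Any finite set of planes is contained, up to multiplication by units, in a finite set of
planes $\H$ with the following property. Let $\sigma(\lambda)\in H^0(S_{\lambda},L)$ be given
for $\lambda\in\H$. Suppose that
\begin{equation}
\label{linear}
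\sigma(\lambda)=a_1\sigma(\lambda_1)+a_2\sigma(\lambda_2)
\quad\text{on } S_{\lambda_1}\cap S_{\lambda_2}
\end{equation}
whenever $\lambda_1,\lambda_2\in\H$ have independent reductions and
$\lambda=a_1\lambda_1+a_2\lambda_2$ is in $\H$, with $a_1,a_2\in A$.
Then there is a $v\in\V$ such that $\sigma(\lambda)=v(\lambda)$ for all $\lambda\in\H$.
\end{lemma}

\begin{proof}
Write $[a,b,b']$ for $e_0+ae_1+be_2+b'e_3$. After a change of basis and scaling, the given planes
have this form. Choose a ring $A_1$ as above that contains their coefficients. Present $A_1$ by
generators $x_1,\ldots,x_r$ and finitely many relations, and write each coefficient as a polynomial
in the $x_i$. Build all these polynomials, including the relations, from $0$, $\pm 1$ and the variables
by finitely many additions and multiplications. Let $\Sigma\subset A$ be the set of values of all
the polynomials that occur along the way. Suppose that a function $d\colon\Sigma\arrow k$ satisfies
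\begin{equation}
\label{leibniz}
d(a+b)=d(a)+d(b),\qquad d(ab)=a\,d(b)+b\,d(a)
\end{equation}
whenever the arguments are in $\Sigma$. By induction, $d(g(x))=\sum (\partial g/\partial x_i)(x)\,d(x_i)$
for each polynomial $g$ that occurs. Applying this to the relations, we see that $d$ is the restriction
of a derivation $A_1\arrow k$, and hence of a derivation $A\arrow k$.

Let $\H$ consist of the planes $[a,b,b']$ with $a,b,b'\in\Sigma$, together with $e_i$ and $e_i-e_j$
for distinct $i,j$ in $\{1,2,3\}$. Every $v\in\V$ gives a solution of (\ref{linear}), and so we are free
to subtract such solutions from $\sigma$. Let $W\subset V$ be the span of the $e_i$. A linear map
$\psi\colon W\arrow V$ gives an $A$-linear element of $\V$ by the formula
\begin{equation}
\label{psi}
v(\lambda/\mu)=(\psi(\lambda)\mu-\lambda\psi(\mu))/\mu^2,
\end{equation}
and then $v(\lambda)=\psi(\lambda)$ on $S_{\lambda}$.

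Let $\delta(\lambda)\in H^1(X,\O)$ be the obstruction to extending $\sigma(\lambda)$ to $X$.
Let $I$ be the ideal sheaf of $S_{\lambda_1}\cap S_{\lambda_2}$. The Koszul sequence
$0\arrow L^{-1}\arrow\O^2\arrow I\otimes L\arrow 0$ shows that $H^0(I\otimes L)$ is spanned by
$\lambda_1$ and $\lambda_2$, and that $H^1(\O)^2$ injects into $H^1(I\otimes L)$. Taking boundaries in
(\ref{linear}), we get $a_i\delta(\lambda)=a_i\delta(\lambda_i)$ for $i=1,2$.
So $\delta(\lambda)=\delta(\lambda_1)$ if $a_1$ is a unit. Such relations connect every element of $\H$ to
$e_0$, and so all the $\delta(\lambda)$ are equal. Represent their common value by a Cech cocycle
$(\delta_{\alpha\beta})$ on an affine open cover $(U_\alpha)$. Since $H^1(X,L)=0$, there are linear maps
$\psi_{\alpha}\colon W\arrow H^0(U_{\alpha},L)$ with
$\psi_{\alpha}(w)-\psi_{\beta}(w)=\delta_{\alpha\beta}w$. Formula (\ref{psi}) for $\psi_{\alpha}$ does not
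depend on $\alpha$, and so it defines an element of $\V$. After subtracting it, all the $\delta(\lambda)$
are zero. Then $\sigma(\lambda)$ lies in $V/k\lambda$, and (\ref{linear}) is a congruence in $V$ modulo the
span of $\lambda_1$ and $\lambda_2$.

Subtracting a suitable $\psi$, we can assume that $\sigma(e_i)=0$ for $0\leq i\leq 3$.
Then $\sigma(e_0+ae_i)=d_i(a)e_i$ for some functions $d_1,d_2,d_3\colon\Sigma\arrow k$. Subtracting a diagonal
$\psi$, we can also assume that $d_i(1)=0$. Now $\sigma(e_i-e_j)$ lies in the span of $e_i$ and $e_j$, and in
the span of $e_0+e_i$ and $e_0+e_j$. So it is zero. The identity $e_0+ae_i=(e_0+ae_j)+a(e_i-e_j)$
then shows that the functions $d_i$ are all equal, say to $d$.

The identities $[a,b,0]=[a,0,0]+be_2=[0,b,0]+ae_1$ give $\sigma[a,b,0]=d(a)e_1+d(b)e_2$, and likewise
for $[a,0,b']$. Next, $[a,b,b']=[a,b,0]+b'e_3=[a,0,b']+be_2$ gives
$$\sigma[a,b,b']=d(a)e_1+d(b)e_2+d(b')e_3.$$
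Finally, the identities
$$[a+b,0,0]=[a,b,0]+b(e_1-e_2),\qquad [a,ab,0]=(1-a)e_0+a[1,b,0]$$
give (\ref{leibniz}). So $d$ extends to a derivation $A\arrow k$, and $\sigma$ is induced by the element
of $\V$ that extends this derivation and kills the functions $e_i/e_j$.
\end{proof}

Many lines of a von Staudt configuration may pass through one point, whereas the joints of a framework
must be disjoint. We get around this by making many copies of a line that are forced to move together.

Fix $n\geq\max(11,2c+5)$. A {\it grid }is a collection of $2n$ planes $\lambda_i$, $\mu_j$, for
$i,j\in\Z/n$, such that after reduction any four are linearly independent and the common point of any three
is not in $\Delta$. The lines of the grid are the $n^2$ lines $\gamma_{ij}=\lambda_i\cap\mu_j$.

\begin{lemma}
\label{copies}
Fix a grid, and a finite list of pairs $(\gamma,x)$ with $\gamma$ a line of the grid and $x\in\gamma(k)$.
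There is a framework made of copies of lines of the grid with the following properties.

(i) For every motion, there are sections $\sigma(\lambda)\in H^0(S_{\lambda},L)$, one for each plane of the
grid, such that the motion $s$ of every copy of $\gamma_{ij}$ is given by $s(\lambda_i)=\sigma(\lambda_i)$
and $s(\mu_j)=\sigma(\mu_j)$.

(ii) To each pair $(\gamma,x)$ in the list we can assign its own copy of $\gamma$, with no joint over $x$.
\end{lemma}

\begin{proof}
A vertex of gap $g$ means a point $\gamma_{ij}\cap\gamma_{i,j\pm g}$ or $\gamma_{ij}\cap\gamma_{i\pm g,j}$,
where $1\leq g\leq 5$. Each vertex lies on exactly two lines of the grid, and the 20 vertices on a given line
are distinct after reduction. The framework has layers $0,1,\ldots,N$, each containing one copy of each line.
Within layer 0, join the lines at all vertices of gap 1 or 2. For $0\leq t<N$, let $g_t\in\{3,4,5\}$ be congruent
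to $t$ modulo 3. At each vertex of gap $g_t$, join each of the two lines in layer $t$ to the other line in layer
$t+1$. No point is used twice.

Consider a motion. By (b), the sections $s(\lambda_i)$ on the copies of $\gamma_{i0}$ and $\gamma_{i1}$ in layer 0
come from a section $\sigma(\lambda_i)$. Each of $\gamma_{i2},\ldots,\gamma_{i,n-1}$ is joined to its two predecessors,
and so $s(\lambda_i)=\sigma(\lambda_i)$ on all of them, by (a). The same argument gives $\sigma(\mu_j)$. A line in layer
$t+1$ is joined to two lines of layer $t$ in each of its two planes. So (i) follows from (a), by induction on $t$.

A copy in a layer $t\geq 1$ has joints only at vertices of two of the three gaps $3,4,5$. So, given $(\gamma,x)$, among any
three consecutive such layers there is one whose copy of $\gamma$ has no joint over $x$. This proves (ii) for large $N$.
\end{proof}

Any two distinct planes over $k$ can be completed to a grid over $k$, as $\lambda_0$ and $\mu_0$, by choosing
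the other planes one at a time in general position. (This uses that $\Delta$ contains no line.) A given choice of the
other planes works for an open set of pairs. By quasi-compactness, finitely many choices suffice for all pairs.
Lift the planes in these choices to $A$, and call them the {\it auxiliary planes}.

Next, we choose some curves that detect poles of elements of $\V$. Suppose that $v\in\V$ does not extend to a
derivation $\O_{X_A}\arrow\O_X$ on all of $X$. Since $X_A$ is smooth over $A$, $v$ is locally the sum of a regular
derivation and a rational vector field on $X$, and somewhere that vector field has a pole along a prime divisor. Near a
general point $P$ of the divisor, it has the form $w/g^a$, where $g$ is a local equation for the divisor, $a>0$, and
$w(P)\neq 0$. Two general sections of $L$ that vanish at $P$ define a smooth curve $C'$, with every component meeting $X^0$,
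which is not tangent to $w(P)$. Lift the two sections to $A$. Then $v_{C'}$ has a pole at $P$. Since $\V$ has finite
dimension, there are finitely many such {\it test curves }$C'_A$ with the property that if $v_{C'}$ is regular for all of
them, then $v$ is regular on $X$. By $(*)$, such a $v$ kills $A$, and so it is a vector field on $X$.

Let $C'_A$ be either $C_A$ or a test curve. The regular sections of its normal bundle and the sections $v_{C'}$, for
$v\in\V$, span a finite-dimensional space $U$ of sections over $C'\cap X^0$. Choose distinct points $P_1,\ldots,P_r$ of
$C'\cap X^0$ and a 1-dimensional subspace of the normal space at each, such that no nonzero element of $U$ takes values in
all these subspaces. Lift each $P_i$ to an $A$-point of $C'_A$. Since $\pi$ is etale there, we can choose a line through
$\pi(P_i)$ whose inverse image has the chosen normal direction at $P_i$. Call these lines the {\it pins}.

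We now assemble the framework. Apply Lemma \ref{staudt} to the auxiliary planes together with two planes defining each pin.
For every two planes of $\H$ with independent reductions, complete them to a grid by auxiliary planes. Take the disjoint
union of $C_A$, the test curves, and a framework as in Lemma \ref{copies} for each of these grids. Add the following joints,
using Lemma \ref{copies}(ii) to provide a fresh copy of a line each time that one is needed.

\begin{itemize}
\item Whenever two lines, from the same grid or from different grids, lie in a common plane of $\H$, have distinct reductions,
and meet outside $\Delta$, join a copy of one to a copy of the other.
\item For each pin, put one joint at $P_i$ between $C'_A$ and a copy of the pin.
\end{itemize}

Consider a motion of this framework. All copies of a line in a given grid move in the same way. Let $\lambda$ be a plane of
one of the grids, with its section $\sigma(\lambda)$, and let $\gamma$ be a line of any grid such that $\gamma\subset\lambda$.
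The first grid has $n$ lines in $\lambda$, no three of them concurrent. Those whose reductions differ from that of $\gamma$
meet $\gamma$ in at least $(n-1)/2\geq c+2$ distinct points, and at least two of these points are outside $\Delta$.
By (a), the motion $s$ of $\gamma$ satisfies $s(\lambda)=\sigma(\lambda)$.

By the uniqueness in (b), it follows that $\sigma(\lambda)$ does not depend on the grid containing $\lambda$. It also follows
that (\ref{linear}) holds, because $\lambda_1\cap\lambda_2$ is a line of a grid and $s(\lambda)$ is linear in $\lambda$.
By Lemma \ref{staudt}, there is one element $v\in\V$ that induces the motion of every copy of every line. If $s'$ is the motion
of $C$ or of a test curve $C'$, then the pins force $s'-v_{C'}=0$. In particular, $v_{C'}$ is regular for every test curve.
So $v$ is a vector field on $X$, and it induces the whole motion.

To increase $m$ by 1, take $N$ so large that the top layer of one grid is not used for the added joints, and add a single line
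of layer $N+1$, joined to layer $N$ in the usual way. Lemma \ref{rigid} is proved.
\end{proof}

\section{Lifting cycles}

\begin{theorem}
\label{lift}
Let $R$ be a noetherian henselian local ring whose residue field $k$ is $\overline{\F}_p$ or is algebraically closed of finite
transcendence degree over $\Q$. Let $\X$ be a smooth projective scheme over $R$ with special fiber $X$, and let $A$ be an Artin
quotient of $R$ such that $X_A$ satisfies $(*)$.

(1) If $X$ is a Calabi-Yau 3-fold, then $K_0(\X)\arrow K_0(X_A)$ is surjective.

(2) Suppose that $\X$ is an abelian scheme of relative dimension 3, with a principal polarization given by a line bundle $\Theta$.
Then the image of $K_0(\X)\arrow K_0(X_A)$ contains every class $\xi$ with trivial determinant such that $c_2(\xi|_X)$ is numerically
equivalent to a rational multiple of $c_1(\Theta)^2$.
\end{theorem}

Corollary \ref{witt} is the case $A=W_n(\overline{\F}_p)$ of (1). Every element of $CH^2(X)$ is $c_2$ of a class with trivial
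determinant, since $c_2(\O_Z)=-[Z]$ for an integral curve $Z$. So the case $A=k$ lifts 1-cycles up to rational equivalence.

\begin{proof}
Fix an ample line bundle $\O(1)$ on $\X$, equal to $\Theta$ in case (2). Any class $\xi$ can be written as $[E]-[E']$, where $E$ is a
vector bundle of rank $r\geq 2$ and $E'$ is a sum of powers of $\O(1)$. The determinant of $E$ lifts to $\X$. That is clear in case (2).
In case (1), $H^2(X,\O)=0$ by Serre duality, and so the Picard scheme of $\X$ is smooth over $R$ at every point of its special fiber.

For large $j$, any section of $E(j)$ on $X$ lifts to $X_A$. Moreover, by Kleiman's Bertini theorem, which holds in any characteristic,
$r-1$ general sections on $X$ have rank at least $r-2$ everywhere and are dependent along a smooth curve $C$ \cite[section 3]{Kleiman}.
Lifts of these sections are dependent along a subscheme $C_A$ that is locally defined by two equations, and so $C_A$ is smooth over $A$.
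The exact sequence
$$0\arrow\O^{r-1}\arrow E(j)\arrow I_{C_A}\otimes\det E(j)\arrow 0$$
shows that it suffices to lift the class $[\O_{C_A}]$.

Apply Lemma \ref{rigid} with $L=\O(a)$, for a large $a$ that is invertible in $k$, and then Lemma \ref{duality}. This gives
$f\colon D_A\arrow X_A$ with $h^1(D,N_f)\leq h^0(X,TX)$ and
$$[f_*\O_{D_A}]=[\O_{C_A}]+m(1-[L^{-1}])^2-\sum_P[\O_P]$$
in $K_0(X_A)$, where $P$ runs over the joints. The $A$-points $P$ lift to $R$-points, since $R$ is henselian. So it suffices to lift
$[f_*\O_{D_A}]$.

Embed $D_A$ in some $\P^N_A$ in such a way that $H^1(D,\O_{\P^N}(1))=0$, and view $D_A$ as a subscheme of $X_A\times\P^N$.
The normal bundle $N'$ of $D$ in $X\times\P^N$ is an extension of $N_f$ by $T\P^N|_D$, and so $H^1(N')=H^1(N_f)$. Suppose that the Hilbert
scheme of $\X\times\P^N$ is smooth over $R$ at $[D]$. Then the $A$-point $[D_A]$ lifts to an $R$-point $[D_R]$. The direct image of
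$\O_{D_R}$ on $\X$ is coherent and flat over $R$, so it has a finite locally free resolution, and its class is the lift that we want.
In case (1) we have $H^1(N')=0$, and the proof is complete.

In case (2) we have $h^1(N')\leq 3$, and we prove smoothness by a semiregularity argument in the spirit of Bloch \cite{Bloch}.
A 1-cycle $z$ on $X$ defines a homomorphism $\alpha_z\colon\Pic^0(X)\arrow X$, which takes a line bundle $M$ to the sum of the 0-cycle
$c_1(M)\cdot z$. It depends only on the numerical class of $z$, and for $z=c_1(\Theta)^2$ it is $\pm 2\phi^{-1}$, where
$\phi\colon X\arrow\Pic^0(X)$ is the polarization \cite{Matsusaka}. So, if $z$ is numerically a rational multiple of $c_1(\Theta)^2$, then
$\alpha_z=\nu(z)\phi^{-1}$ for a rational number $\nu(z)$, which must be an integer. This applies to $C$, whose class is $c_2(E(j))$, and
$$\nu(f_*D)=\nu(C)\pm 2a^2m.$$

Assume first that $\nu=\nu(f_*D)$ is invertible in $k$. Let $W_0$ be $k$ in characteristic zero, and $W(k)$ otherwise. The deformations of $X$
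as an abelian scheme are pro-represented by $W_0[[t_1,\ldots,t_9]]$, and we can choose the coordinates so that $\phi$ deforms exactly over
$t_1=t_2=t_3=0$ \cite[section 2]{Oort}. The pairs consisting of such a deformation $X'$ and a flat deformation $D'\subset X'\times\P^N$ of $D$
are pro-represented by a ring
$$W_0[[t_1,\ldots,t_9,u_1,\ldots,u_h]]/J,$$
where $J$ lies in the maximal ideal $\mathfrak m$ and has at most $h^1(N')\leq 3$ generators \cite[section I.2]{Kollar}.

For such a pair over an Artin ring, consider the Deligne pairing on $D'$ of two line bundles pulled back from $\Pic^0(X')$. This is a line bundle on
$\Pic^0(X')\times\Pic^0(X')$, trivial along both zero sections. So it defines a homomorphism $\Pic^0(X')\arrow X'$, which lifts $\pm\nu\phi^{-1}$.
The homomorphism kills the subgroup scheme of $\nu$-torsion, because that group scheme is etale. So it is divisible by $\nu$, and $\phi$ lifts to $X'$.
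This proves that $t_1,t_2,t_3$ belong to $J$. They are independent in $\mathfrak m/\mathfrak m^2$, hence in $J/\mathfrak mJ$, and so they generate $J$.
Thus the deformations of the pair are formally smooth over the deformations of $(X,\phi)$. By base change to the completion of $R$, the Hilbert scheme
is smooth over $R$ at $[D]$.

If the characteristic is not 2, then $\nu$ is invertible for one of any two consecutive values of $m$, and we are done. In characteristic 2, we have
$\nu\equiv\nu(c_2(\xi|_X))\pmod 2$. So we have proved the theorem for those classes $\xi$ for which this number is odd; call them odd. By Oort and Ueno,
$X$ is the Jacobian of a curve of compact type \cite{OU}, and that curve has $\nu=\pm1$. So there is an odd class on $X$. By the case
$A=k=\overline{\F}_2$, it lifts to a class $\eta$ on $\X$. Replacing $\eta$ by $\eta+1-[\det\eta]$, we can assume that its determinant is trivial.
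For any $\xi$ as in (2), either $\xi$ or $\xi+\eta|_{X_A}$ is odd, and so $\xi$ lifts.
\end{proof}

\section{Galois representations}

We consider two families $\X\arrow T$, with $T$ a smooth geometrically connected variety over $\Q$. Each comes with a smooth curve $Z\subset T$,
with parameter $t$, and a rational point $t=0$ on $Z$.

In the {\it quintic case}, $T$ is the space of smooth quintics in $\P^4$, and the family over $Z$ is
$$x_0^5-x_1^5=g_t,\qquad g_t=x_2^5+x_3^5+x_4^5+t\,x_2^2x_3^2x_4.$$
In the {\it abelian case}, $\X$ is a family of principally polarized abelian 3-folds such that $T$ dominates the moduli space, and the family over $Z$ is
$E\times E\times E_t$. Here $E$ is an elliptic curve over $\Q$ with complex multiplication, and $E_t$ is a family of elliptic curves with $E_0=E$ and nonconstant
$j$-invariant. To construct $T$, take the moduli scheme of principally polarized abelian 3-folds with a basis for the sections of the canonical line bundle
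representing 6 times the polarization (compare \cite[section 7.2]{GIT}). Near $t=0$, the family $E\times E\times E_t$ gives a morphism from $Z$ to this scheme.
Let $T$ be the product of this scheme with $Z$, and embed $Z$ as the graph.

Let $F=\Q(T)$. Choose local parameters $t_1,\ldots,t_n$ at the point $0$ such that $t_1|_Z=t$ and $Z$ is defined by $t_2=\cdots=t_n=0$. Starting from $\QQ$, form the
fields of Puiseux series in $t_1,\ldots,t_n$, one variable after another. The elements algebraic over $F$ form an algebraic closure $\FF$ of $F$. The group
$G=\Gal(\QQ/\Q)$ acts on $\FF$ through the coefficients, fixing $F$. So $G$ acts on the Chow groups of $X=\X_{\FF}$. All representations of $G$ below are continuous.

\begin{theorem}
\label{main}
Let $X$ be the geometric generic principally polarized abelian 3-fold or the geometric generic quintic 3-fold, with the action of $G=\Gal(\QQ/\Q)$ just defined.
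Let $l$ be any prime number.

(1) Every irreducible representation of $G$ over $\F_l$ occurs with arbitrarily large multiplicity in finite subquotients of $CH^2(X)/l$.

(2) Every finite $G$-module of order a power of $l$ is a subquotient of $CH^2(X)/l^c$ for some $c$.

(3) $G$ acts faithfully on $CH^2(X)/l$.
\end{theorem}

\begin{proof}
The plan is to map the Chow group of $X$ onto the points of an abelian variety over $\overline{\Q(t)}$, where every representation of $G$ is easy to find.
The Mordell-Weil theorem will then keep these representations from becoming divisible in the Chow group.

Let $k\subset\FF$ be the field of algebraic Puiseux series in $t_1$, an algebraic closure of $\Q(Z)$. The completed local ring of $T$ along $Z$ is
$\Q(Z)[[t_2,\ldots,t_n]]$. So the group $\Pi=\Gal(k/\Q(Z))$ also acts on $\FF$ over $F$, through the coefficients of series in $t_2,\ldots,t_n$.
It contains $G$ as a subgroup, and every cycle on $X$ is fixed by an open subgroup of $\Pi$. Let $Y=\X_k$. Specializing $t_n,\ldots,t_2$ to zero in turn gives a
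$\Pi$-equivariant homomorphism
$$\spe\colon CH^*(X)\arrow CH^*(Y),$$
compatible with products, Chern classes and cycle classes \cite[section 20.3]{Fulton}. Write $CH^2_{\hom}$ for the subgroup of cycles with zero class in $\Q_l$-cohomology.

The Kodaira-Spencer class of $Y$ is not zero. In the abelian case, that is because $j(E_t)$ is not constant. In the quintic case, it is because $x_2^2x_3^2x_4$ is not zero in the
Jacobian ring of the Fermat quintic. So Theorem \ref{lift} applies with $A=k$ and with $R\subset k[[t_2,\ldots,t_n]]$ the strict henselization of $T$ along $Z$.
(In the abelian case the polarization comes from a line bundle $\Theta$, since $R$ is strictly henselian.) Specialization is an isomorphism on cohomology, and so we conclude that
$$\spe\colon CH^2_{\hom}(X)\arrow CH^2_{\hom}(Y)$$
is surjective.

We next define an abelian scheme $B$ over a neighborhood of $0$ in $Z$, and a $\Pi$-equivariant surjection $\kappa\colon CH^2_{\hom}(Y)\arrow B(k)$. In the abelian case, let $p_i$ be the
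three projections of $Y$, let $D_i=p_i^{-1}(0)$, and put
$$B=\Pic^0(E),\qquad \kappa(z)=p_{1*}(z\cdot(D_2-D_3)).$$
Then $\kappa(p_1^*b\cdot D_3)=b$ for $b\in B(k)$. In the quintic case, let $B$ be the Jacobian of the plane curve $\Gamma=\{g_t=0\}$. The hyperplane section $x_0=x_1$ of $Y$ is a cone over
$\Gamma$. Let $q\colon Y'\arrow Y$ be the blow-up of the vertex. The strict transform $S$ of the cone is a ruled surface $p\colon S\arrow\Gamma$, and its normal bundle has degree $1-5=-4$ on
the rulings. Put $\kappa(z)=p_*((q^*z)|_S)$. If $L_x\subset Y$ is the line over $x\in\Gamma(k)$, then $\kappa(L_x-L_y)=-4(x-y)$ by the self-intersection formula. So $\kappa$ is surjective
in both cases. Let
$$\psi=\kappa\circ\spe\colon CH^2_{\hom}(X)\arrow B(k).$$

\begin{lemma}
\label{torsion}
The image under $\psi$ of the $l$-primary torsion subgroup $CH^2(X)[l^{\infty}]$ is finite.
\end{lemma}

\begin{proof}
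We bound the torsion as in \cite[proof of Lemma 2.1]{Totaro}. Bloch and Esnault proved the following \cite[section 1]{BE}, \cite[Theorem 2.2]{Totaro}. Suppose that a smooth projective variety in
characteristic zero has good ordinary reduction over a perfect field of characteristic $l$, and that the reduction has torsion-free crystalline cohomology and a nonzero 3-form. Then some class in its geometric
etale cohomology $H^3(-,\Z/l)$ is not zero at the generic point.

Ordinary principally polarized abelian 3-folds exist over $\overline{\F}_l$, and so do ordinary smooth quintic 3-folds \cite{Illusie}. Both have torsion-free crystalline cohomology, and both have lifts to
$W(\overline{\F}_l)$ with generic moduli. The conclusion of Bloch and Esnault is unchanged by extensions of algebraically closed fields, and so it holds for $X$.

By the Merkurjev-Suslin theorem, $H^3(\FF(X),\Z/l(2))$ injects into $H^3(\FF(X),\Q_l/\Z_l(2))$, and Bloch's map identifies $CH^2(X)[l^{\infty}]$ with the subgroup of classes in $H^3(X,\Q_l/\Z_l(2))$ that
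vanish at the generic point \cite[section 18]{MS}. This is therefore a proper subgroup. The cohomology of $X$ is torsion-free. So the maximal divisible subgroup of $CH^2(X)[l^\infty]$, which has finite index,
corresponds to a proper subspace of $H^3(X,\Q_l(2))$, stable under $\Gal(\FF/F)$.

In the quintic case, the monodromy representation on $H^3$ is irreducible by Lefschetz theory, and so $CH^2(X)[l^{\infty}]$ is finite. In the abelian case, let $\theta=c_1(\Theta)$. The subspace contains $\theta\cdot H^1$,
and the quotient $H^3/\theta\cdot H^1$ is irreducible because the monodromy is Zariski dense in $Sp_6$. So $\theta\cdot\Pic^0(X)[l^{\infty}]$ has finite index in $CH^2(X)[l^{\infty}]$. It remains to see that $\psi$ kills
this subgroup. The class $\spe(\theta)$ differs from $D_1+D_2+D_3$ by an element of the divisible group $\Pic^0(Y)$, whose product with any torsion class is zero. For $b=\sum p_i^*b_i$ in $\Pic^0(Y)$, we have
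$$b\cdot(D_1+D_2+D_3)(D_2-D_3)=D_1\cdot D_2\cdot p_3^*b_3-D_1\cdot D_3\cdot p_2^*b_2.$$
This has image zero under $p_{1*}$, because $b_2$ and $b_3$ have degree zero.
\end{proof}

Let $K$ be a finite Galois extension of $\Q$, with Galois group $H$, and let $r$ be a positive integer. We claim that the $G$-module $B(k)\otimes\Q$ contains $\Q[H]^r$. Choose etale coordinates $u_1,\ldots,u_g$ for $B$ over the
local ring of $Z$ at $0$, vanishing along the zero section. For $\alpha\in K$ and $1\leq j\leq r$, Hensel's lemma gives a unique point $P(\alpha,j)$ in $B(k)$ that reduces to the origin at $t=0$ and has coordinates
$(\alpha t^j,0,\ldots,0)$. Clearly $\sigma P(\alpha,j)=P(\sigma\alpha,j)$ for $\sigma\in G$. Let $\alpha$ run through a normal basis of $K$. Given integers $n_{\alpha j}$, not all zero, let $j_0$ be the least $j$ for which some
$n_{\alpha j}$ is not zero. The formal group law shows that the first coordinate of $\sum n_{\alpha j}P(\alpha,j)$ is $(\sum_{\alpha}n_{\alpha j_0}\alpha)\,t^{j_0}$ plus higher-order terms. So the points are linearly independent,
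which proves the claim.

Let $\Lambda$ be the quotient of $CH^2_{\hom}(X)\otimes\Z_{(l)}$ by its torsion subgroup. The $G$-module $\Lambda\otimes\Q$ is a union of representations of finite groups, and so it is semisimple. Since $\psi$ is surjective, there is a
subrepresentation $U\cong\Q[H]^r$ of $\Lambda\otimes\Q$ on which $\psi$ is injective. Put $M=U\cap\Lambda$.

We now show that $M$ is a finitely generated $\Z_{(l)}$-module. Some open subgroup $\Pi'$ of $\Pi$ acts trivially on $U$. Its fixed field $k'\subset k$ is finitely generated over $\Q$. If $w\in CH^2_{\hom}(X)\otimes\Z_{(l)}$ represents an
element of $M$, then $\sigma w-w$ is torsion for all $\sigma\in\Pi'$. By Lemma \ref{torsion}, there is an integer $a$, independent of $w$, such that $l^a\psi(w)$ is fixed by $\Pi'$. Thus $l^a\psi$ embeds $M$ in the quotient of
$B(k')\otimes\Z_{(l)}$ by its torsion. That module is finitely generated, by the Mordell-Weil theorem for finitely generated fields \cite{LN}.

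So $M$ is an $H$-stable lattice in $\Q[H]^r$. The groups $\Lambda/M$ and $CH^2(X)/CH^2_{\hom}(X)$ are torsion-free. For every $c\geq 1$, we therefore have maps of $G$-modules
$$M/l^c\hookrightarrow\Lambda/l^c\twoheadleftarrow CH^2_{\hom}(X)/l^c\hookrightarrow CH^2(X)/l^c.$$
That is, $M/l^c$ is a subquotient of $CH^2(X)/l^c$.

By the Brauer-Nesbitt theorem, $M/l$ has the same composition factors as $\F_l[H]^r$. Since $K$ and $r$ are arbitrary, this proves (1). A finite $H$-module of order a power of $l$ is a quotient of $\Z_{(l)}[H]^r$ for some $r$, and
$\Z_{(l)}[H]^r$ embeds in $M$ with finite index. This proves (2).

Finally, suppose that $\sigma\in G$ acts trivially on $CH^2(X)/l$. Then it acts on $M$ by an automorphism of finite order which is the identity modulo $l$. By Minkowski's lemma, $\sigma^2$ acts trivially on $M$, and so $\sigma^2=1$ in $H$.
This holds for every $K$. So the kernel of the action is a normal subgroup of $G$ of exponent at most 2. By the Artin-Schreier theorem, it is either trivial or generated by a complex conjugation. Complex conjugation is not central in $G$,
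and so the kernel is trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ceresa}]
By rigidity of Chow groups modulo $l$ \cite{Lecomte}, it suffices to treat the geometric generic fiber $X$. Let $F'$ be the field generated over $F$ by the torsion points of $X$. Every principally polarized quotient of $X$ by a finite subgroup is
defined over $F'$, and $\Gal(\FF/F')$ acts on its Ceresa cycle modulo $l$ by a sign \cite[sections 1 and 3]{Totaro}. By specialization to $0\in T$, the torsion subgroup of $X$ is isomorphic as a $G$-module to that of $E(\QQ)^3$. Since $E$ has
complex multiplication, $G$ acts on it through a solvable group. So $G$ also acts through a solvable group on the span of the pullbacks of Ceresa cycles in $CH^2(X)/l$.

Take an irreducible representation of $G$ over $\F_l$ with image the alternating group $A_5$. It does not occur in that span, but it occurs infinitely often in $CH^2(X)/l$, by Theorem \ref{main}. So the quotient is infinite.
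\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AK} A.~Albano and S.~Katz. Lines on the Fermat quintic threefold and the infinitesimal generalized Hodge conjecture.
{\it Trans.\ Amer.\ Math.\ Soc.\ }{\bf 324} (1991), 353--368.

\bibitem{Belyi} G.~Belyi. On Galois extensions of a maximal cyclotomic field.
{\it Math.\ USSR Izv.\ }{\bf 14} (1980), 247--256.

\bibitem{Bloch} S.~Bloch. Semi-regularity and de Rham cohomology.
{\it Invent.\ Math.\ }{\bf 17} (1972), 51--66.

\bibitem{BE} S.~Bloch and H.~Esnault. The coniveau filtration and non-divisibility for algebraic cycles.
{\it Math.\ Ann.\ }{\bf 304} (1996), 303--314.

\bibitem{BEKp} S.~Bloch, H.~Esnault, and M.~Kerz. $p$-adic deformation of algebraic cycle classes.
{\it Invent.\ Math.\ }{\bf 195} (2014), 673--722.

\bibitem{BEK0} S.~Bloch, H.~Esnault, and M.~Kerz. Deformation of algebraic cycle classes in characteristic zero.
{\it Algebr.\ Geom.\ }{\bf 1} (2014), 290--310.

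\bibitem{Clemens} H.~Clemens. Homological equivalence, modulo algebraic equivalence, is not finitely generated.
{\it Publ.\ Math.\ IHES }{\bf 58} (1983), 19--38.

\bibitem{CK} H.~Clemens and H.~Kley. Counting curves that move with threefolds.
{\it J.\ Algebraic Geom.\ }{\bf 9} (2000), 175--200.

\bibitem{Fulton} W.~Fulton. {\it Intersection theory. }Springer (1984).

\bibitem{GHS} T.~Graber, J.~Harris, and J.~Starr. Families of rationally connected varieties.
{\it J.\ Amer.\ Math.\ Soc.\ }{\bf 16} (2003), 57--67.

\bibitem{Green} M.~Green. Griffiths' infinitesimal invariant and the Abel-Jacobi map.
{\it J.\ Differential Geom.\ }{\bf 29} (1989), 545--555.

\bibitem{GG} M.~Green and P.~Griffiths. Formal deformation of Chow groups.
{\it The legacy of Niels Henrik Abel}, 467--509. Springer (2004).

\bibitem{Illusie} L.~Illusie. Ordinarit\'e des intersections compl\`etes g\'en\'erales.
{\it The Grothendieck Festschrift}, v.~2, 375--405. Birkh\"auser (1990).

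\bibitem{Kleiman} S.~Kleiman. Geometry on Grassmannians and applications to splitting bundles and smoothing cycles.
{\it Publ.\ Math.\ IHES }{\bf 36} (1969), 281--297.

\bibitem{Kollar} J.~Koll\'ar. {\it Rational curves on algebraic varieties. }Springer (1996).

\bibitem{LN} S.~Lang and A.~N\'eron. Rational points of abelian varieties over function fields.
{\it Amer.\ J.\ Math.\ }{\bf 81} (1959), 95--118.

\bibitem{Lecomte} F.~Lecomte. Rigidit\'e des groupes de Chow.
{\it Duke Math.\ J.\ }{\bf 53} (1986), 405--426.

\bibitem{Luders} M.~L\"uders. Algebraization for zero-cycles and the $p$-adic cycle class map. arXiv:1709.05622.

\bibitem{Matsusaka} T.~Matsusaka. On a characterization of a Jacobian variety.
{\it Mem.\ Coll.\ Sci.\ Univ.\ Kyoto Ser.\ A Math.\ }{\bf 32} (1959), 1--19.

\bibitem{MS} A.~Merkurjev and A.~Suslin. $K$-cohomology of Severi-Brauer varieties and the norm residue homomorphism.
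{\it Math.\ USSR Izv.\ }{\bf 21} (1983), 307--340.

\bibitem{Mnev} N.~Mn\"ev. The universality theorems on the classification problem of configuration varieties and convex polytopes varieties.
{\it Topology and geometry: Rohlin Seminar}, 527--543. Lecture Notes in Math.\ 1346, Springer (1988).

\bibitem{GIT} D.~Mumford, J.~Fogarty, and F.~Kirwan. {\it Geometric invariant theory}, 3rd ed. Springer (1994).

\bibitem{Nori} M.~Nori. Cycles on the generic abelian threefold.
{\it Proc.\ Indian Acad.\ Sci.\ Math.\ Sci.\ }{\bf 99} (1989), 191--196.

\bibitem{Oort} F.~Oort. Finite group schemes, local moduli for abelian varieties, and lifting problems.
{\it Compositio Math.\ }{\bf 23} (1971), 265--296.

\bibitem{OU} F.~Oort and K.~Ueno. Principally polarized abelian varieties of dimension two or three are Jacobian varieties.
{\it J.\ Fac.\ Sci.\ Univ.\ Tokyo Sect.\ IA Math.\ }{\bf 20} (1973), 377--381.

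\bibitem{Ramakrishna} R.~Ramakrishna. Deforming Galois representations and the conjectures of Serre and Fontaine-Mazur.
{\it Ann.\ of Math.\ }{\bf 156} (2002), 115--154.

\bibitem{RS} A.~Rosenschon and V.~Srinivas. The Griffiths group of the generic abelian 3-fold.
{\it Cycles, motives and Shimura varieties}, 449--467. Tata Inst.\ Fund.\ Res.\ (2010).

\bibitem{Scavia} F.~Scavia. Varieties over $\QQ$ with infinite Chow groups modulo almost all primes.
{\it J.\ London Math.\ Soc.\ }{\bf 110} (2024).

\bibitem{Schoen} C.~Schoen. Complex varieties for which the Chow group mod $n$ is not finite.
{\it J.\ Algebraic Geom.\ }{\bf 11} (2002), 41--100.

\bibitem{Totaro} B.~Totaro. Complex varieties with infinite Chow groups modulo 2.
{\it Ann.\ of Math.\ }{\bf 183} (2016), 363--375. (Numbering as in arXiv:1502.02071.)

\bibitem{Vakil} R.~Vakil. Murphy's law in algebraic geometry: badly-behaved deformation spaces.
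{\it Invent.\ Math.\ }{\bf 164} (2006), 569--590.

\bibitem{Voisin} C.~Voisin. The Griffiths group of a general Calabi-Yau threefold is not finitely generated.
{\it Duke Math.\ J.\ }{\bf 102} (2000), 151--186.

\end{thebibliography}

\end{document}
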